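\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\renewcommand\P{\mathbb{P}}
\newcommand\eps{\varepsilon}
\newcommand\cO{\mathcal{O}}
\newcommand\cJ{\mathcal{J}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fc{\mathfrak{c}}
\newcommand\fm{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
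\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Multiplier ideals at very general points]{A sharp B\'ezout inequality for multiplier ideals\\ at very general points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14C20, 14F18, 13A35}
\keywords{Seshadri constant, multiplier ideal, log canonical threshold, test ideal, Okounkov body}

\begin{abstract}
Ein, K\"uchle and Lazarsfeld conjectured that, at a very general point, a nef and big divisor $L$ on an $n$-dimensional complex projective variety is as positive as a very ample one. We prove the log canonical form of this prediction with the optimal constant: at a very general point, every effective divisor $D$ has log canonical threshold at least $1/(L^{n-1}\cdot D)$. This follows from a B\'ezout inequality for multiplier ideals in which the canonical class does not appear. If $D$ is nef, then the codimension $c$ components of the zero scheme of $\mathcal J(D)$ that pass through very general points have total degree at most $L^{n-c}\cdot D^c/c!$. The constant $c!$ is optimal in every codimension. We also show that an isolated non-klt point of $D$ at a very general point forces the moving Seshadri constant of $D$ to be at least one there. The proofs use reduction to positive characteristic.
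\end{abstract}

\maketitle

\section{Introduction}

Varieties are defined over $\C$, except where we reduce modulo a prime. Let $X$ be a smooth projective variety of dimension $n\geq 1$, and $L$ be a nef and big divisor on $X$. The local positivity of $L$ at a point $x$ is measured by the \emph{Seshadri constant}
$$
\eps(L;x)=\inf_{x\in C}\frac{L\cdot C}{\mult_xC},
$$
where $C$ runs over irreducible curves. By the works of K\"uronya--Lozovanu \cite{KL} and Park--Shin \cite{PS}, it is the size of the largest inverted standard simplex in an infinitesimal Okounkov body of $L$ over $x$.

The main problem about this invariant is to bound it from below. Miranda's examples show that there is no uniform bound at special points. For a very general point $x$, Ein--K\"uchle--Lazarsfeld \cite{EKL} proved that $\eps(L;x)\geq 1/n$, and conjectured that $\eps(L;x)\geq 1$, as Ein--Lazarsfeld \cite{EL} had shown for ample divisors on surfaces. Their method was developed further in \cite{N}, \cite{AI}, \cite{B}, but the resulting bounds still tend to zero as $n$ grows.

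The inequality $\eps(L;x)\geq 1$ would let us use $L$ in B\'ezout's theorem as if it were very ample. For an effective divisor $D$ through $x$, it gives $\mult_xD\leq L^{n-1}\cdot D$, and hence the bound $\lct_x(D)\geq 1/(L^{n-1}\cdot D)$ for the log canonical threshold. The theorem of \cite{EKL} gives these inequalities up to the factor $n^{n-1}$ (see \cite[Corollary 7.2]{F}). Our first result is that the second one holds unconditionally, and that it improves with the codimension of the singularity.

\begin{theorem}\label{main1}
Let $X$ be a smooth projective variety of dimension $n$, and $x\in X$ be a very general point. For every nef and big divisor $L$ and every effective $\R$-divisor $D$ passing through $x$, we have
$$
\lct_x(D)\geq\frac{1}{L^{n-1}\cdot D}.
$$
More precisely, if $(X,\lct_x(D)\cdot D)$ has a log canonical center of codimension $c$ through $x$, then
$$
\lct_x(D)\geq\frac{(c!)^{1/c}\,(L^n)^{1-1/c}}{L^{n-1}\cdot D}.
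$$
\end{theorem}

Here and below, \emph{very general} means outside a countable union $\Sigma$ of proper closed subsets. The set $\Sigma$ is fixed in Subsection \ref{subsec-nota}, and it depends on neither $L$ nor $D$. Equality in the second inequality occurs for all $1\leq c\leq n$ (see Example \ref{ex-sharp}). Since $(c!)^{1/c}>c/e$, the bound grows linearly in $c$, like the bound of de Fernex--Ein--Musta\c{t}\u{a} \cite{dFEM} for homogeneous ideals. The closest earlier result known to us is due to Hwang \cite{H}. On a Fano manifold of Picard number one, he bounded the log canonical threshold at a general point by the inverse of the degree of $D$ on a covering family of rational curves.

Theorem \ref{main1} is a consequence of a bound for the whole multiplier ideal $\cJ(D)$. Its zero set is the non-klt locus $\Nklt(D)$ of the pair $(X,D)$. For $1\leq c\leq n$, consider the cycle
$$
Z_c(D):=\sum_F\length\big(\cO_{X,F}/\cJ(D)_F\big)\cdot F,
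$$
where $F$ runs over the codimension $c$ irreducible components of $\Nklt(D)$ that contain a very general point. The main result of the paper is the following.

\begin{theorem}\label{main2}
Let $X$ be a smooth projective variety of dimension $n$, $D$ be an effective $\R$-divisor, and $L$ be a nef $\R$-divisor on $X$. For $1\leq c\leq n$, we have the following:
\begin{enumerate}[wide]
\item[$(1)$] $n!\cdot\deg Z_n(D)\leq\vol_X(D)$.
\item[$(2)$] $c!\cdot\big(L^{n-c}\cdot Z_c(D)\big)\leq L^{n-c}\cdot D^c$ if $D$ is nef.
\item[$(3)$] $c!\cdot\big(L^{n-c}\cdot Z_c(D)\big)\cdot(L^n)^{c-1}\leq(L^{n-1}\cdot D)^c$.
\end{enumerate}
\end{theorem}

The constants $n!$ and $c!$ cannot be improved. Each point in $(1)$ is very general on its own, but the points may be in arbitrarily special position relative to one another.

It is useful to compare $(1)$ with the Nadel vanishing theorem. If $\Nklt(D)$ is finite and $M$ is a divisor such that $M-D$ is ample, then vanishing bounds the colength of $\cJ(D)$ by $h^0(X,K_X+M)$. On an abelian variety this number is $M^n/n!$. In general it depends on the canonical class and can be arbitrarily large when $M^n$ is fixed. Theorem \ref{main2} says that, at very general points, every variety obeys the bound of an abelian variety.

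The same method bounds Seshadri constants from below. We write $\eps(||D||;x)$ for the moving Seshadri constant.

\begin{theorem}\label{main3}
Let $X$ be a smooth projective variety, $x\in X$ be a very general point, and $D$ be an effective $\R$-divisor with $\cJ(D)\subseteq\fm_x^s$ for an integer $s\geq1$. Then
$$
D\cdot C\geq s\cdot\mult_xC
$$
for every irreducible curve $C\not\subseteq\Nklt(D)$ through $x$. If $x$ is an isolated point of $\Nklt(D)$, then $D$ is big and $\eps(||D||;x)\geq s$. In this case, every infinitesimal Okounkov body of $D$ over $x$ contains the inverted standard simplex of size $s$.
\end{theorem}

Theorem \ref{main3} is in the tradition of the proof of Dyson's lemma by Esnault--Viehweg \cite{EV} (see also \cite{W}), where weak positivity is applied on a product of varieties, and of the product theorem in \cite{H}. Positivity of this kind does not account for the factorials in Theorem \ref{main2}. For an isolated point with $s=1$, it gives only $\vol_X(D)\geq1$, while Theorem \ref{main2} gives $\vol_X(D)\geq n!$.

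As in \cite{EKL}, our starting point is that a divisor which is singular at a very general point moves in a family, whose equation $f$ can be differentiated in the parameter directions. In characteristic zero, each derivative weakens the singularity. We instead reduce modulo $p$, raise $f$ to a power proportional to $q=p^e$, and take all its divided derivatives of order less than $q$ in each parameter. By the theorem of Hara--Yoshida \cite{HY}, these derivatives generate exactly the Frobenius power $\cJ^{[q]}$ of the multiplier ideal. By running through a fine sequence of exponents, we then show that the sections of a divisor close to $qD$ span $\cO/\cJ^{[q]}$ as a vector space. This is a form of separation of Frobenius jets in the sense of Musta\c{t}\u{a}--Schwede \cite{MS}. The colength of $\cJ^{[q]}$ is $q^n$ times that of $\cJ$, and there are about $q^n\vol_X(D)/n!$ sections, which explains the factorial.

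We do not prove the conjecture of \cite{EKL} itself. A bound for log canonical thresholds controls multiplicities only up to the factor $n$.

\medskip

Section \ref{sec_prelim} collects the definitions and the results that we quote. Section \ref{sec_main} starts with some basic lemmas, and then proves Theorems \ref{main2} and \ref{main3}. In Section \ref{sec_lct}, we deduce Theorem \ref{main1}, and give further consequences and examples.

\section{Preliminaries}\label{sec_prelim}

\subsection{Notations}\label{subsec-nota}
Varieties are irreducible, and a divisor is integral unless it is called a $\Q$-divisor or an $\R$-divisor. Let $k\subseteq\C$ be a countable algebraically closed subfield. A complex point of a variety defined over $k$ is \emph{$k$-generic} if it lies on no proper closed subset defined over $k$.

From now on, $X$ is a smooth projective variety of dimension $n\geq 1$. Since the N\'eron--Severi group is finitely generated, we can fix a countable algebraically closed subfield $k_0\subseteq\C$ such that $X$ is defined over $k_0$ and every divisor on $X$ is numerically equivalent to one defined over $k_0$. Let $\Sigma$ be the union of the countably many proper closed subsets of $X$ defined over $k_0$. A point of $X$ is \emph{very general} if it lies outside $\Sigma$, that is, if it is $k_0$-generic.

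Let $L$ be a nef and big divisor. By Kodaira's lemma over $k_0$, a multiple of $L$ is numerically equivalent to the sum of an ample divisor and an effective divisor supported in $\Sigma$. Hence $L$ is nef and big on every subvariety not contained in $\Sigma$, and so
\begin{equation}\label{eq-degree}
L^{\dim F}\cdot F\geq1\quad\text{for every subvariety $F\not\subseteq\Sigma$.}
\end{equation}

\subsection{Multiplier ideals}
Our reference is \cite[Chapter 9]{L}. For a prime divisor $E$ over a smooth variety $Y$, let $A_Y(E)$ be its log discrepancy. For a nonzero ideal sheaf $\fa$ and $\mu\geq0$, the \emph{multiplier ideal} $\cJ(Y,\fa^\mu)$ consists of the functions $h$ such that
\begin{equation}\label{eq-mult}
\ord_E(h)>\mu\ord_E(\fa)-A_Y(E)
\end{equation}
for all $E$. It is enough to test the prime divisors on one log resolution. The ideal $\cJ(D)$ of an effective $\R$-divisor $D$ is defined in the same way, and
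$$
\lct_x(D):=\inf\{\lambda>0\mid x\in\Nklt(\lambda D)\}.
$$
A \emph{log canonical center} of $(Y,D)$ is the center $F$ of a prime divisor $E$ with $\ord_E(D)=A_Y(E)$, where we require the pair to be log canonical at the generic point of $F$. We use two standard facts.

\begin{enumerate}[wide, labelindent=0pt]
\item[(M1)] (\cite[Theorem 9.5.35]{L}) If $Y\to T$ is a surjective morphism of smooth varieties, then $\cJ(Y,\fa^\mu)\cdot\cO_{Y_t}=\cJ\big(Y_t,(\fa\cdot\cO_{Y_t})^\mu\big)$ for all $t$ in a dense open subset of $T$.
\item[(M2)] (\cite[Examples 9.2.29 and 9.5.9]{L}) If $H$ is a general member of a free linear system, then $\cJ(D+\eta H)=\cJ(D)$ for $0\leq\eta<1$, and $\cJ(H,D|_H)=\cJ(D)\cdot\cO_H$.
\end{enumerate}
If the data are defined over an algebraically closed subfield of $\C$, then so are the multiplier ideals, and the open sets in (M1) and (M2) can be chosen over that subfield.

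\subsection{Test ideals}\label{subsec-test}
Let $S$ be the coordinate ring of a smooth affine variety over a perfect field of characteristic $p>0$. The letter $q$ always denotes a power of $p$. For an ideal $\fb$, let $\fb^{[q]}$ be the ideal generated by the $q$-th powers of its elements, and $\fb^{[1/q]}$ be the smallest ideal $J$ with $\fb\subseteq J^{[q]}$. If $S$ is free over its subring $S^q$ of $q$-th powers with basis $\{e_\alpha\}$, and $g=\sum h_\alpha^qe_\alpha$, then $(g)^{[1/q]}$ is generated by the $h_\alpha$. The ideals $(\fa^{\lceil\mu q\rceil})^{[1/q]}$ increase with $q$, and their stable value is the \emph{test ideal} $\tau(\fa^\mu)$. See \cite[Section 2]{BMS} for these facts. In particular,
\begin{equation}\label{eq-test}
\fa^{\lceil\mu q\rceil}\subseteq\tau(\fa^\mu)^{[q]}\quad\text{for all $q$.}
\end{equation}
The Frobenius map of a regular local ring $R$ of dimension $n$ is flat, so
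\begin{equation}\label{eq-kunz}
\length(R/\fb^{[q]})=q^n\cdot\length(R/\fb)
\end{equation}
for every ideal $\fb\subseteq R$ of finite colength.

Any finite collection of complex varieties, morphisms, coherent sheaves, sections and points has a model over a finitely generated $\Z$-subalgebra $\Lambda\subseteq\C$. By a \emph{general reduction}, we mean the geometric fiber of the model over a closed point of a sufficiently small dense open subset of $\Spec\Lambda$. We denote an object and its reduction by the same symbol. The following theorem is the main external input of the paper.

\begin{theorem}[{\cite[Theorem 6.8]{HY}, see also \cite[Theorem 5.11]{TW}}]\label{thm-HY}
Let $\fa$ be a nonzero ideal on a smooth complex affine variety $Y$, and $\mu\geq0$ be a rational number. In a general reduction, $\tau(\fa^\mu)$ is the reduction of $\cJ(Y,\fa^\mu)$.
\end{theorem}

The open subset of $\Spec\Lambda$ depends on $\mu$. We will only apply the theorem to finitely many exponents at a time.

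\subsection{Seshadri constants}\label{subsec-ses}
We recall from \cite[Section 6]{ELMNP} the properties of the moving Seshadri constant that we need. The function $\eps(||-||;x)$ is continuous and homogeneous on $N^1(X)_\R$, and it vanishes outside the big cone. It equals $\eps(D;x)$ if $D$ is nef. For a big divisor $D$, we have
$$
\eps(||D||;x)=\limsup_{m\to\infty}\frac{s(mD;x)}{m},
$$
where $s(mD;x)$ is the largest integer $s\geq-1$ such that $|mD|$ separates $s$-jets at $x$.

The \emph{inverted standard simplex} of size $\xi$ is the convex hull of the points $\mathbf 0$, $\xi\mathbf e_1$, $\xi(\mathbf e_1+\mathbf e_2),\ldots,\xi(\mathbf e_1+\mathbf e_n)$ in $\R^n$. If $\eps(||D||;x)\geq\xi>0$, then every infinitesimal Okounkov body of $D$ over $x$ contains this simplex (\cite[Theorem C]{KL}, \cite[Theorem 1.2 and Lemma 3.2]{PS}).

\section{Local positivity via multiplier ideals}\label{sec_main}

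This section contains the proofs of Theorems \ref{main2} and \ref{main3}.

\subsection{Basic lemmas}
We first reduce to countably many linear systems.

\begin{lemma}\label{lem-approx}
Let $D$ be an effective $\R$-divisor on $X$. There are divisors $M_j$ defined over $k_0$, members $G_j\in|M_j|$, and rational numbers $\lambda_j>0$ such that $D_j:=\lambda_jG_j$ satisfies the following:
\begin{enumerate}[wide]
\item[$(1)$] $\cJ(D_j)=\cJ(D)$.
\item[$(2)$] $D_j-D$ is ample, and its class tends to zero in $N^1(X)_\R$ as $j\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix very ample divisors $B$ and $A$ over $k_0$ such that $A-K_X-nB$ is ample. By Kodaira vanishing and Castelnuovo--Mumford regularity, $|bA-P|$ is free for every $b\geq1$ and every numerically trivial divisor $P$.

Given $j\geq 1$, we slightly increase the coefficients of $D$ to get a $\Q$-divisor $D'$ such that $\cJ(D')=\cJ(D)$ and $D'-D+\frac1jA$ is ample. Take $m=bj\geq2$ such that $mD'$ is integral. Write $mD'=M'+P$, where $M'$ is defined over $k_0$ and $P$ is numerically trivial. For a general $H\in|bA-P|$, put
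$$
M_j:=M'+bA,\qquad G_j:=mD'+H,\qquad\lambda_j:=\frac1m.
$$
Then $(1)$ follows from (M2), and $(2)$ holds since $D_j\equiv D'+\frac1jA$.
\end{proof}

The next two lemmas are the core of the argument. They take place over an algebraically closed field $\Bbbk$ of characteristic $p>0$. Let $U$ and $T$ be smooth affine varieties, and assume that $T$ has \'etale coordinates $t_1,\ldots,t_d$. Put
$$
S:=\cO(U)\otimes_\Bbbk\cO(T)\quad\text{and}\quad S_q:=\cO(U)\otimes_\Bbbk\cO(T)^q.
$$
The subring $S_q$ contains $S^q$, and $S$ is a free $S_q$-module on the monomials $t^\alpha$ with $0\leq\alpha_1,\ldots,\alpha_d<q$. For $g\in S$, we write
$$
g=\sum_\alpha g_\alpha t^\alpha\quad\text{with $g_\alpha\in S_q$},
$$
and let $\fc_q(g)\subseteq S$ be the ideal generated by the coefficients $g_\alpha$. If $V\subseteq\cO(U)$ is a linear subspace and $g\in V\otimes\cO(T)$, then each $g_\alpha$ lies in $V\otimes\cO(T)$ as well.

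The following lemma is in the spirit of the relative test ideals of Patakfalvi--Schwede--Zhang \cite{PSZ}.

\begin{lemma}\label{lem-coeff}
Let $g\in S$, $\mu>0$, and $J\subseteq S$ be an ideal. Let $y\in U$ be a closed point such that the restriction $g_y\in\cO(T)$ of $g$ to $\{y\}\times T$ is nonzero. Suppose that
\begin{enumerate}[wide]
\item[$(1)$] $\tau(g^\mu)=J$,
\item[$(2)$] $\tau(g_y^\mu)=J\cdot\cO_{\{y\}\times T}$, and
\item[$(3)$] $S/J$ is flat over $\cO(U)$.
\end{enumerate}
Then for every $q\gg0$, we have $\fc_q(g^{\lceil\mu q\rceil})=J^{[q]}$ in a neighborhood of $\{y\}\times T$.
\end{lemma}

\begin{proof}
Put $a:=\lceil\mu q\rceil$ and $\fc:=\fc_q(g^a)$. Let $J'\subseteq S_q$ be the ideal generated by the $q$-th powers of the elements of $J$, so that $J^{[q]}=\bigoplus_\alpha J't^\alpha$. By $(1)$ and (\ref{eq-test}), we have $g^a\in J^{[q]}$. Thus the coefficients of $g^a$ lie in $J'$, and $\fc\subseteq J^{[q]}$.

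Write $g_y^a=\sum h_\alpha^qt^\alpha$ in $\cO(T)$. The coefficients of $g^a$ restrict to the functions $h_\alpha^q$ on $\{y\}\times T$. For $q\gg0$, the $h_\alpha$ generate $\tau(g_y^\mu)$. By $(2)$, the ideals $\fc$ and $J^{[q]}$ therefore have the same image in $S/\fm_yS$. Hence
$$
J^{[q]}=\fc+\big(J^{[q]}\cap\fm_yS\big).
$$

Since $S_q=\cO(U)\otimes_{\cO(U)^q}S^q$, the $\cO(U)$-algebra $S_q/J'$ is the base change of $S/J$ by the $q$-th power map of $\cO(U)$. It is flat over $\cO(U)$ by $(3)$. As $S/J^{[q]}$ is free over $S_q/J'$, it is also flat over $\cO(U)$, and so $J^{[q]}\cap\fm_yS=\fm_yJ^{[q]}$. We obtain $J^{[q]}=\fc+\fm_yJ^{[q]}$, and conclude by Nakayama's lemma.
\end{proof}

\begin{lemma}\label{lem-span}
Let $R$ be a localization of $S$ containing $K:=\Bbbk(T)$. Let $V\subseteq\cO(U)$ be a $\Bbbk$-linear subspace, $VK\subseteq R$ be its $K$-linear span, and $\fb\subseteq R$ be an ideal. If $g\in S$ satisfies $gR\subseteq VK+\fb^{[q]}$, then
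$$
\fc_q(g)R\subseteq VK+\fb^{[q]}.
$$
\end{lemma}

\begin{proof}
Inverting an element is the same as inverting its $q$-th power. Hence $R$ is a free module on the monomials $t^\alpha$ over a localization $R_q$ of $S_q$ which contains all $q$-th powers of elements of $R$. Let $\rho_\alpha\colon R\to R_q\subseteq R$ be the $R_q$-linear map taking the coefficient of $t^\alpha$. It preserves $\fb^{[q]}$, because this ideal is generated by elements of $R_q$. It preserves $VK$, because $V\subseteq R_q$ and $\rho_\alpha(K)\subseteq K^q$. For $u\in R_q$, we thus get
$$
ug_\alpha=\rho_\alpha(ug)\in VK+\fb^{[q]}.
$$
The right-hand side is a $K$-vector space and $R_q$ spans $R$ over $K$. Therefore it contains $g_\alpha R$ for every $\alpha$.
\end{proof}

\subsection{The case of a fixed linear system}
We return to characteristic zero. In this subsection, $k\subseteq\C$ is any countable algebraically closed field of definition of $X$. We fix a divisor $M$ defined over $k$, an arbitrary complex member $G\in|M|$, and a rational number $\lambda>0$.

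We place $G$ in a family. An equation of $G$ is a point $t_0$ of the affine space $H^0(X,M)$. Let $T$ be the smallest closed subset of this space that is defined over $k$ and contains $t_0$. Then $T$ is irreducible, and $t_0$ is a $k$-generic point of it. After replacing $T$ by a dense open subset defined over $k$, we may assume that it is smooth and affine with \'etale coordinates. Let
$$
f\in H^0(X,M)\otimes\cO(T)
$$
be the universal section. Choose a dense affine open subset $U\subseteq X$ and a global section of $M$ without zeros on $U$, both defined over $k$. Dividing by this section, we regard $H^0(X,M)$ as a subspace of $\cO(U)$ containing $1$, and $f$ as an element of $S:=\cO(U\times T)$. Put
$$
J_\mu:=\cJ(U\times T,f^\mu)\subseteq S.
$$
Since $t_0$ is $k$-generic, (M1) gives
\begin{equation}\label{eq-restrict}
J_\mu\cdot\cO_{U\times\{t_0\}}=\cJ(\mu G)|_U.
\end{equation}
We now apply (M1) and generic flatness to the other projection. Given finitely many exponents $\mu$, we can shrink $U$ over $k$ so that
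\begin{equation}\label{eq-good}
\begin{gathered}
S/J_\mu\text{ is flat over }\cO(U),\\
f_y\neq0\ \text{ and }\ J_\mu\cdot\cO_{\{y\}\times T}=\cJ(T,f_y^\mu)\ \text{ for every }y\in U.
\end{gathered}
\end{equation}
All $k$-generic points of $X$ still lie in $U$. By Theorem \ref{thm-HY}, for any fixed $y\in U$, the conditions (\ref{eq-good}) give the hypotheses of Lemma \ref{lem-coeff} in a general reduction.

\begin{proposition}\label{prop-points}
Let $\Gamma$ be the set of isolated points of $\Nklt(\lambda G)$ that are $k$-generic in $X$. Then we have
$$
n!\sum_{x\in\Gamma}\length\big(\cO_{X,x}/\cJ(\lambda G)_x\big)\leq\vol_X(\lambda M).
$$
\end{proposition}

\begin{proof}
We may assume that $\Gamma\neq\emptyset$. Resolve the base ideal of $|M|$ over $k$, and remove the fixed part from the pullbacks of $M$ and $G$. This changes nothing near $k$-generic points, and does not increase the volume. So we may also assume that $M$ is nef.

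\smallskip
\noindent\emph{Step 1. A semilocal ring.}
Let $W_1,\ldots,W_u$ be the irreducible components of the zero set of $J_\lambda$ that dominate both $U$ and $T$ and are generically finite over $T$. Let $W$ be their union, and $I\subseteq S$ be its ideal. Let $R$ be the semilocal ring of $U\times T$ at the generic points of the $W_j$, and put $\fm:=IR$. The ring $R$ contains $K:=\C(T)$, and it is the semilocal ring of $X_K$ at finitely many closed points. In particular, its localizations at maximal ideals are regular of dimension $n$. It does not change when we shrink $U$.

Let $x\in\Gamma$. Any component of the zero set of $J_\lambda$ through $(x,t_0)$ is defined over $k$, so it dominates $U$ and $T$. By (\ref{eq-restrict}), its fiber over $t_0$ has an isolated point, so it is one of the $W_j$. Over a dense open subset of $T$ defined over $k$, the set $W$ meets no other component, and the part of $\Spec S/J_\lambda$ supported on $W$ is finite and flat over $T$. Its degree is
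$$
\nu:=\dim_KR/J_\lambda R.
$$
By (\ref{eq-restrict}), the sum of lengths in the proposition is at most $\nu$. It remains to show that $n!\,\nu\leq(\lambda M)^n$.

\smallskip
\noindent\emph{Step 2. Two auxiliary choices.}
Take an ample divisor $A$ over $k$ so positive that its sections separate $1$-jets simultaneously at the above closed points of $X_K$. After shrinking $U$, we trivialize $A$ on $U$ by a global section. The spaces $H^0(X,aM+a'A)$ with $a,a'\geq0$ are then subspaces of $\cO(U)$ that increase with $a$ and $a'$, and we have
\begin{equation}\label{eq-jets}
H^0(X,A)K+\fm^2=R.
\end{equation}
Next, fix a log resolution of the ideal $fI$. Let $b\geq1$ be an integer such that $\ord_E(f)\leq b$ for all prime divisors $E$ on it.

Now let $N$ be a positive integer such that $\ell:=\lambda N$ is an integer. Note that $A$ and $b$ do not depend on $N$. We claim that
\begin{equation}\label{eq-step}
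\cJ\big(U\times T,(f^iI^b)^{1/N}\big)R\subseteq J_{(i+1)/N}R\quad\text{for $0\leq i<\ell$.}
\end{equation}
Indeed, let $E$ be a prime divisor on the resolution whose center contains some $W_j$. If $\lambda\ord_E(f)<A_{U\times T}(E)$, then $E$ imposes no condition (\ref{eq-mult}) on $J_{(i+1)/N}$, since $(i+1)/N\leq\lambda$. Otherwise, the center of $E$ lies in the zero set of $J_\lambda$, so it equals the component $W_j$. Then $\ord_E(I)\geq1$, and hence $\ord_E(f^iI^b)\geq(i+1)\ord_E(f)$. This proves the claim.

\smallskip
\noindent\emph{Step 3. Reduction modulo $p$.}
Shrink $U$ so that (\ref{eq-good}) holds for the exponents $\mu=i/N$ with $0\leq i<\ell$. Since every $W_j$ dominates $U$, we can choose a point $y\in U$ such that $\{y\}\times T$ meets every $W_j$.

We pass to a general reduction of all these data over an algebraically closed field $\Bbbk$ of characteristic $p$. The varieties $X,U,T$ remain smooth and irreducible. The $W_j$ remain distinct subvarieties which are dominant and generically finite over $T$ and meet $\{y\}\times T$, and $I$ is still the ideal of their union. We define $K=\Bbbk(T)$, $R$ and $\fm$ as before. The number $\nu$ is the degree of a finite flat scheme over an open subset of $T$. The equality (\ref{eq-jets}) expresses the surjectivity of a map of coherent sheaves on an open subset of $T$. The inclusions (\ref{eq-step}) are inclusions of ideals on an open set meeting every $W_j$. Hence all three are preserved. Finally, $\ell M+bA$ remains ample with the same self-intersection number.

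For the rest of the proof, $J_{i/N}$ denotes the reduced-modulo-$p$ ideal. Let $q\gg0$, and put $r:=\lceil q/N\rceil$. By Theorem \ref{thm-HY}, (\ref{eq-test}) and (\ref{eq-step}), we have
\begin{equation}\label{eq-upper}
f^{ir}\fm^{br}\subseteq J_{(i+1)/N}^{[q]}R\quad\text{for $0\leq i<\ell$.}
\end{equation}
We also apply Lemma \ref{lem-coeff} with $g=f^i$ and $\mu=1/N$. Any neighborhood of $\{y\}\times T$ contains the generic points of the $W_j$, so we get
\begin{equation}\label{eq-lower}
\fc_q(f^{ir})R=J_{i/N}^{[q]}R\quad\text{for $0\leq i<\ell$.}
\end{equation}

\smallskip
\noindent\emph{Step 4. Counting sections.}
Consider the space
$$
V:=H^0\big(X,r(\ell M+bA)\big)\subseteq\cO(U).
$$
By (\ref{eq-jets}), each quotient $\fm^h/\fm^{h+1}$ is spanned by products of $h+1$ elements of $H^0(X,A)K$. It follows that $H^0(X,brA)K+\fm^{br}=R$. We multiply this equality by $f^{ir}\in H^0(X,irM)K$, and use (\ref{eq-upper}) to obtain
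$$
f^{ir}R\subseteq VK+J_{(i+1)/N}^{[q]}R.
$$
Lemma \ref{lem-span} and (\ref{eq-lower}) then yield
$$
J_{i/N}^{[q]}R\subseteq VK+J_{(i+1)/N}^{[q]}R\quad\text{for $0\leq i<\ell$.}
$$
Since $J_0=S$, these $\ell$ inclusions together give
$$
R=VK+J_\lambda^{[q]}R.
$$
By (\ref{eq-kunz}), the quotient $R/J_\lambda^{[q]}R$ has dimension $q^n\nu$ over $K$. Therefore
$$
q^n\nu\leq\dim_\Bbbk V=\frac{r^n}{n!}(\ell M+bA)^n+O(r^{n-1}).
$$
Letting $q\to\infty$ with $p$ and $N$ fixed, we find that
$$
n!\,\nu\leq\Big(\lambda M+\frac bNA\Big)^n.
$$
Both sides have the same value in characteristic zero. Letting $N\to\infty$, we finish the proof.
\end{proof}

\begin{proposition}\label{prop-curves}
Let $x\in X$ be a $k$-generic point with $\cJ(\lambda G)\subseteq\fm_x^s$ for an integer $s\geq1$. Then we have the following:
\begin{enumerate}[wide]
\item[$(1)$] $\lambda M\cdot C\geq s\cdot\mult_xC$ for every irreducible curve $C\not\subseteq\Nklt(\lambda G)$ through $x$.
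\item[$(2)$] If $x$ is an isolated point of $\Nklt(\lambda G)$, then $\eps(||\lambda M||;x)\geq s$.
\end{enumerate}
\end{proposition}

\begin{proof}
Shrink $U$ so that (\ref{eq-good}) holds for $\mu=\lambda$. We pass to a general reduction of the data, including $x$, $t_0$ and $C$. The curve $C$ remains reduced and irreducible, with the same degree and the same multiplicity at $x$. The reduction $J$ of $\cJ(\lambda G)$ satisfies $J\subseteq\fm_x^s$ and $J\cdot\cO_{C,x}\neq0$.

Let $q\gg0$ and $a:=\lceil\lambda q\rceil$. By Lemma \ref{lem-coeff} with $y=x$, the coefficients of $f^a$ generate $J_\lambda^{[q]}$ at the point $(x,t_0)$. These coefficients lie in $H^0(X,aM)\otimes\cO(T)$. Evaluating them at $t_0$ and using (\ref{eq-restrict}), we get sections of $aM$ that generate $J^{[q]}$ at $x$. One of them does not vanish identically on $C$. It vanishes to order at least $sq$ at $x$, so
$$
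aM\cdot C\geq sq\cdot\mult_xC.
$$
Letting $q\to\infty$, we obtain $(1)$.

For $(2)$, let $\pi\colon X'\to X$ be a resolution of the base ideal of $|M|$ over $k$, and write $\pi^*|M|=|M'|+F$ with $|M'|$ free. Then $\pi$ is an isomorphism over a neighborhood of $x$, and $x':=\pi^{-1}(x)$ is a $k$-generic point outside $\Supp(F)$. We apply $(1)$ to $G':=\pi^*G-F\in|M'|$. No curve through $x'$ lies in $\Nklt(\lambda G')$, so $\eps(\lambda M';x')\geq s$. In particular, $M'$ and $M$ are big. Since $s(mM;x)\geq s(mM';x')$ for all $m$, the assertion follows from Subsection \ref{subsec-ses}.
\end{proof}

\subsection{The general case}
We now pass to arbitrary divisors and to components of positive dimension.

\begin{proof}[Proof of Theorem \ref{main2}]
The divisors $D_j$ of Lemma \ref{lem-approx} satisfy $Z_c(D_j)=Z_c(D)$, and they are ample if $D$ is nef. By continuity of volumes and intersection numbers, we may therefore assume that $D=\lambda G$, where $\lambda$ is rational, $G\in|M|$, and $M$ is defined over $k_0$. Then $(1)$ is Proposition \ref{prop-points} with $k=k_0$.

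The inequalities $(2)$ and $(3)$ are continuous and homogeneous in $L$, so we may assume that $L$ is very ample and defined over $k_0$. Let $k_1\supseteq k_0$ be a countable algebraically closed field of definition of $G$. Choose a $k_1$-generic point
$$
H=(H_1,\ldots,H_{n-c})\in\Pi:=|L|^{n-c},
$$
and put $Y:=H_1\cap\cdots\cap H_{n-c}$ (so $Y=X$ if $c=n$). Then $Y$ is a smooth variety of dimension $c$, defined over the algebraic closure $k$ of the field $k_0(H)$. By (M2), we have $\cJ(Y,D|_Y)=\cJ(D)\cdot\cO_Y$.

Let $F$ be a component of $Z_c(D)$. It meets $Y$ transversally in $L^{n-c}\cdot F$ points. These points lie on no other component of $\Nklt(D)$, and $\cO_X/\cJ(D)$ is Cohen--Macaulay at each of them. Thus they are isolated points of $\Nklt(D|_Y)$, and the colength of $\cJ(Y,D|_Y)$ at each one equals the coefficient of $F$ in $Z_c(D)$.

We claim that every point $y\in F\cap Y$ is $k$-generic in $Y$. The incidence variety $\mathcal I\subseteq X\times\Pi$ is defined over $k_0$, and is a locally trivial bundle over $X$ whose fibers are products of projective spaces. Its restriction $\mathcal I_F$ to $F$ is irreducible of dimension $\dim\Pi$, and is defined over $k_1$. Since $H$ is $k_1$-generic in $\Pi$, the point $(y,H)$ is $k_1$-generic in $\mathcal I_F$. Suppose that a proper closed subset $\mathcal W\subseteq\mathcal I$ defined over $k_0$ contains $(y,H)$. Then it contains $\mathcal I_F$. The points of $X$ whose whole fiber lies in $\mathcal W$ form a proper closed subset defined over $k_0$, so $F\subseteq\Sigma$, which is a contradiction. Hence $(y,H)$ is $k_0$-generic in $\mathcal I$. The field $k_0(y,H)$ then has transcendence degree $\dim\mathcal I-\dim\Pi=c$ over $k_0(H)$, which proves the claim.

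Now Proposition \ref{prop-points}, applied to $Y$ and $k$, gives
$$
c!\cdot\big(L^{n-c}\cdot Z_c(D)\big)\leq\vol_Y(D|_Y).
$$
If $D$ is nef, then the right-hand side is $L^{n-c}\cdot D^c$, and $(2)$ follows. In general, Fujita approximation and the Hodge-type inequality for nef divisors (\cite[Theorems 11.4.4 and 1.6.1]{L}) give
$$
\vol_Y(D|_Y)\cdot\big((L|_Y)^c\big)^{c-1}\leq\big((L|_Y)^{c-1}\cdot D|_Y\big)^c.
$$
Since $(L|_Y)^c=L^n$ and $(L|_Y)^{c-1}\cdot D|_Y=L^{n-1}\cdot D$, we obtain $(3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Apply Proposition \ref{prop-curves} with $k=k_0$ to the divisors $D_j$ of Lemma \ref{lem-approx}, and let $j\to\infty$. This gives the inequality for curves. If $x$ is isolated in $\Nklt(D)$, then it also gives $\eps(||D||;x)\geq s$ by continuity. The assertions on bigness and Okounkov bodies follow from Subsection \ref{subsec-ses}.
\end{proof}

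\section{Log canonical thresholds}\label{sec_lct}

In this section, we prove Theorem \ref{main1} and draw some consequences. A log canonical center need not be a component of the non-klt locus, but the usual tie-breaking argument makes it one.

\begin{proposition}\label{prop-centers}
Let $D$ be an effective $\R$-divisor, and $F_1,\ldots,F_u$ be distinct log canonical centers of $(X,D)$ of codimension $c$, each containing a very general point. Then the inequalities of Theorem \ref{main2} hold with $F_1+\cdots+F_u$ in place of $Z_c(D)$, where $c=n$ in $(1)$.
\end{proposition}

\begin{proof}
Let $\fa$ be the ideal sheaf of $F_1\cup\cdots\cup F_u$. Take an ample divisor $B$ such that $\fa\otimes\cO_X(B)$ is globally generated, and let $H$ be the divisor of a general section of this sheaf. For $0<\theta\ll\eta<1$, put
$$
D':=(1-\theta)D+\eta H.
$$
Near the generic point of $F_i$, the pair $(X,(1-\theta)D)$ is klt, so (M2) shows that $(X,D')$ is klt away from $F_i$. Let $E_i$ be a prime divisor with center $F_i$ and $\ord_{E_i}(D)=A_X(E_i)$. Then
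$$
\ord_{E_i}(D')\geq(1-\theta)A_X(E_i)+\eta\geq A_X(E_i).
$$
Hence $F_i$ is a component of $\Nklt(D')$, and $Z_c(D')\geq F_1+\cdots+F_u$. Note that $D'$ is nef if $D$ is. We apply Theorem \ref{main2} to $D'$, and let $\theta$ and $\eta$ tend to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Put $\lambda:=\lct_x(D)$. The pair $(X,\lambda D)$ is log canonical near $x$, and has at least one log canonical center through $x$. Let $F$ be such a center, and $c$ be its codimension. By (\ref{eq-degree}) and Proposition \ref{prop-centers}, we have
$$
c!\cdot(L^n)^{c-1}\leq c!\cdot(L^{n-c}\cdot F)\cdot(L^n)^{c-1}\leq\lambda^c\,(L^{n-1}\cdot D)^c.
$$
This is the second inequality of the theorem. The first one follows since $c!\geq1$ and $L^n\geq1$.
\end{proof}

Let $M$ be a big divisor, and $E$ be a prime divisor over $X$. The valuation $\ord_E$ filters the section ring of $M$, and so defines a \emph{filtered Okounkov body} (see \cite{BC}, \cite[Section 2]{PS}). This is the region under the graph of a concave function on an Okounkov body of $M$. Its height is
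$$
\mu(M;E):=\sup\left\{\frac{\ord_E(\sigma)}{m}\;\middle|\;m\geq1,\ 0\neq\sigma\in H^0(X,mM)\right\}.
$$
We also consider the \emph{local alpha invariant}
$$
\alpha_x(M):=\inf\{\lct_x(D)\mid0\leq D\equiv M\}.
$$

\begin{corollary}\label{cor-alpha}
Let $L$ be a nef and big divisor, and $x$ be a very general point. For every big divisor $M$ and every prime divisor $E$ over $X$ whose center contains $x$, we have
$$
\mu(M;E)\leq A_X(E)\cdot(L^{n-1}\cdot M).
$$
Moreover, $\alpha_x(L)\geq1/L^n$.
\end{corollary}

\begin{proof}
For an effective $\R$-divisor $D$ through $x$, we have $\lct_x(D)\cdot\ord_E(D)\leq A_X(E)$. Both assertions now follow from Theorem \ref{main1}.
\end{proof}

When $L$ is ample, an arbitrarily small loss in the constant lets us replace the set of very general points by a Zariski open set.

\begin{corollary}\label{cor-open}
Let $L$ be an ample divisor, and $0<\delta<1$. There is a dense Zariski open subset $X_\delta\subseteq X$ such that $(X,D)$ is klt on $X_\delta$ for every effective $\R$-divisor $D$ with $L^{n-1}\cdot D\leq\delta$.
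\end{corollary}

\begin{proof}
Fix a very ample divisor $B$, and ample divisors $B_1,\ldots,B_\rho$ that form a basis of $N^1(X)_\R$. Put $\kappa:=L^{n-1}\cdot(K_X+nB+\sum B_i)$, and take an integer $m\geq2$ with $m\delta+\kappa<m-1$. The effective divisors $G$ with $L^{n-1}\cdot G<m-1$ form a bounded family. Hence the set
$$
\Xi:=\left\{x\in X\;\middle|\;\lct_x(G)\leq\frac1{m-1}\text{ for some such $G$}\right\}
$$
is constructible. By Theorem \ref{main1}, it contains no very general point, so it is not dense. Let $X_\delta$ be the complement of its closure.

Suppose that $L^{n-1}\cdot D\leq\delta$ and $x\in\Nklt(D)$. Then $\ord_E(D)\geq A_X(E)$ for some prime divisor $E$ whose center contains $x$. Write $mD\equiv\sum a_iB_i$, and put $M:=\sum(\lfloor a_i\rfloor+1)B_i$. Since $M-mD$ is ample, the sheaf $\cO_X(K_X+nB+M)\otimes\cJ(mD)$ is globally generated, by Nadel vanishing and Castelnuovo--Mumford regularity (\cite[Proposition 9.4.26]{L}). The divisor $G$ of a nonzero section satisfies $L^{n-1}\cdot G\leq m\delta+\kappa<m-1$. By (\ref{eq-mult}), we have $\ord_E(G)>(m-1)A_X(E)$. Thus $x\in\Xi$.
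\end{proof}

\begin{remark}\label{rem-homog}
Suppose that a connected algebraic group acts on $X$ with a dense orbit. A very general element of the group moves any given finite subset of the orbit out of $\Sigma$, and it preserves numerical classes. Theorems \ref{main1}, \ref{main2} and \ref{main3} therefore hold with ``very general point'' replaced by ``point of the dense orbit''.
\end{remark}

\begin{corollary}
Let $X$ be a simple abelian variety, and $D$ be a nonzero effective $\R$-divisor on $X$. Then $\lct_x(D)\geq1/\eps(D;0)$ for every $x\in X$.
\end{corollary}

\begin{proof}
Let $0<\lambda<1/\eps(D;0)$. Take an irreducible curve $C$ through $0$ with $\lambda D\cdot C<\mult_0C$. By Theorem \ref{main3} and Remark \ref{rem-homog}, we have $x+C\subseteq\Nklt(\lambda D)$ for every $x\in\Nklt(\lambda D)$. Since $X$ is simple, a finite sum $C+\cdots+C$ equals $X$. As $\Nklt(\lambda D)\neq X$, it must be empty.
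\end{proof}

We close by showing that the constants are optimal and that the points have to be very general.

\begin{example}\label{ex-sharp}
Let $X=(\P^1)^n$, and $D$ be the sum of the $n$ coordinate divisors through a very general point. Take $L=D$. The pair $(X,D)$ has $\binom nc$ log canonical centers of codimension $c$, each of degree $(n-c)!$. Since
$$
c!\cdot\binom nc\cdot(n-c)!=n!=L^{n-c}\cdot D^c,
$$
all the inequalities of Proposition \ref{prop-centers} are equalities. The divisors $D'$ in its proof then show that the constants in Theorem \ref{main2} cannot be increased.

For Theorem \ref{main1}, fix $1\leq c\leq n$, and let $X=\P\big(\cO(1,\ldots,1)\oplus\cO^{\oplus(n-c)}\big)$ over $(\P^1)^c$. Let $L$ be the tautological divisor, and $D$ be the pullback of the sum of the $c$ coordinate divisors through the image of $x$. Then $L$ is nef and $L^n=L^{n-1}\cdot D=c!$. We have $\lct_x(D)=1$, and the fiber through $x$ is a log canonical center of codimension $c$. So the second inequality of Theorem \ref{main1} is an equality, and so is the first when $c=1$.

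Finally, let $X=\P\big(\cO(d)\oplus\cO^{\oplus(n-1)}\big)$ over $\P^1$ with $d\geq1$. The tautological divisor $L$ has $L^n=d$, and $|L|$ has a member containing any given fiber with multiplicity $d$. Hence $\alpha_x(L)=1/d$ at a very general point, and Corollary \ref{cor-alpha} is sharp for every dimension and degree.
\end{example}

\begin{example}
For every $m\geq3$, Miranda's construction (\cite[Example 5.2.1]{L}) gives a smooth surface $X$ fibered over $\P^1$, an ample divisor $L$, and a reduced irreducible fiber $C$ with $L\cdot C=1$ which has a point $x$ of multiplicity $m$. Then $\lct_x(C)\leq2/m$. The nef $\Q$-divisor $D=\frac2mC$ has $x$ as an isolated non-klt point, but $D^2=D\cdot C=0$. Thus Theorems \ref{main1}, \ref{main2} and \ref{main3} all fail if special points are allowed.
\end{example}

\end{document}
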